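\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\sO}{\mathcal O}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sK}{\mathcal K}
\newcommand{\sF}{\mathcal F}
\newcommand{\sH}{\mathcal H}
\newcommand{\sV}{\mathcal V}
\newcommand{\db}{\bar\partial}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\NA}{\overline{\mathrm{NA}}}
\DeclareMathOperator{\nd}{nd}
\DeclareMathOperator{\Supp}{Supp}

\title{Adjoint $(1,1)$-classes on semi-log canonical spaces}
\author{Claude}
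\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the basepoint-free theorem for transcendental $(1,1)$-classes on semi-log canonical pairs, in every dimension and over an arbitrary complex analytic base.
\end{abstract}

\maketitle

\section{Introduction}

A compact K\"ahler manifold may carry very few divisors. Filip and Tosatti therefore asked for a basepoint-free theorem for cohomology classes:

\begin{conjecture}\label{conj}\cite[Conj.1.2]{FT18}
On a compact K\"ahler manifold $X$, every nef $(1,1)$-class $\alpha$ with $\alpha-K_X$ nef and big is the pull-back of a K\"ahler class under a fibration.
\end{conjecture}

They settled the case of surfaces. H\"oring \cite{Hor18}, completing work of Tosatti and Zhang, treated threefolds on which $\alpha-K_X$ is K\"ahler. Das and Hacon obtained klt threefolds \cite{DH25} and projective varieties \cite{DH24}, and J.~Zhang obtained classes of numerical dimension at most three \cite{Zha25}. Finally Hacon and Xie proved the conjecture in every dimension, even for compact K\"ahler generalised klt pairs \cite[Thm.1.4]{HX26}.

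For line bundles more is known. Fujino's theorem \cite{Fuj22b} holds for projective morphisms of complex spaces, for semi-log canonical (slc) pairs, and under the ``nef and log big'' hypothesis of Reid and Fukuda. We show that $(1,1)$-classes behave in the same way. For a space $X$ over a pointed space $(S,0)$ we write $X_0$ for the reduced fibre over $0$.

\begin{theorem}\label{main}
Let $\pi:X\to S$ be a proper morphism of complex spaces, let $0\in S$, and let $(X,\Delta)$ be an slc pair. Let $\alpha$ be a $(1,1)$-class on $X$ that is nef on $X_0$. Suppose that $\alpha-(K_X+\Delta)$ is K\"ahler on $X_0$ or, more generally, nef and log big over $0$.

Then, after shrinking $S$, there are a proper morphism $f:X\to Z$ over $S$ and a K\"ahler class $\alpha_Z$ on $Z$ such that
$$
\alpha=f^*\alpha_Z,\qquad f_*\sO_X=\sO_Z,\qquad R^jf_*\sO_X=0\quad (j>0).
$$
If $\alpha-(K_X+\Delta)$ is K\"ahler on $X_0$, then $-(K_X+\Delta)$ is $f$-ample.
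\end{theorem}

As far as we know this is new already for compact log canonical pairs, and also for smooth $X$ and $\Delta=0$ when $S$ is arbitrary. Earlier results in families include the case of a projective central fibre \cite{HLR26} and certain degenerations over a disc \cite{Ext26}. Here $\pi$ need not be flat, and nefness on the neighbouring fibres is part of the conclusion. Neither ``slc'' nor ``log big'' can be omitted (Remark \ref{sharp}).

To construct $f$ we do not even need the class to extend from $X_0$ to $X$, so $X$ need not be K\"ahler. The following statement contains Theorem \ref{main} and also covers generalised klt pairs.

\begin{theorem}\label{precise}
Let $\pi:X\to S$ be proper, and let $\alpha$ be a nef class on $X_0$. Suppose that one of the following holds.
\begin{enumerate}[\rm (a)]
\item $(X,\Delta)$ is slc and $\alpha-(K_X+\Delta)$ is nef and log big over $0$.
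\item $X$ is normal, and there are a resolution $g:M\to X$ and an snc $\R$-divisor $B$ with coefficients $<1$ such that $g_*B\geq0$ and $g^*\alpha-(K_M+B)$ is nef and big over $0$.
\end{enumerate}
Then, after shrinking $S$, there is a proper morphism $f:X\to Z$ over $S$ with $f_*\sO_X=\sO_Z$ and $R^jf_*\sO_X=0$ for $j>0$, such that for every subvariety $V\subset X_0$ the dimension of $f(V)$ is the numerical dimension of $\alpha|_V$. Any extension of $\alpha$ to $X$ is, near $X_0$, the pull-back of a K\"ahler class on $Z$.
\end{theorem}

Suppose that $X$ is K\"ahler. The $(1,1)$-classes defined near $X_0$ span a subspace of $H^2(X_0,\R)$, in which the K\"ahler classes form an open cone. Let $\NA$ be the dual cone.

\begin{corollary}\label{cone}
Let $(X,\Delta)$ be a K\"ahler slc pair, proper over $S$. There are countably many rational curves $\Gamma_i\subset X_0$ with $0<-(K_X+\Delta)\cdot\Gamma_i\leq 2\dim X$ and
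$$
\NA=\NA_{K_X+\Delta\geq0}+\sum\R^+[\Gamma_i].
$$
Over a neighbourhood of $0$, every $(K_X+\Delta)$-negative extremal face is contracted by a projective morphism onto a K\"ahler space.
\end{corollary}

We prove first that a contraction of the non-klt subspace extends to $X$ (Theorem \ref{nklt}). For compact $X$ this is a variant of \cite[Thm.1.6]{HX26}, and the induction over jumping numbers that we use is taken from that paper. In the relative case this induction only contracts the infinitesimal neighbourhoods of $X_0$. The blowing-down theorems of Artin and Fujiki do not apply to them, because $f$ need not be an isomorphism off $X_0$. Our main new tool is Proposition \ref{conv}, which produces convergent functions by an iteration of $L^2$-estimates. We then pass to slc pairs one stratum at a time, using Koll\'ar's springs \cite[Ch.4]{Kol13}.

Like Hacon and Xie we depend on Ou's characterisation of uniruled K\"ahler manifolds \cite{Ou25}. We do not use their results or the K\"ahler MMP, so we also get a new proof of Conjecture \ref{conj}. We do not treat generalised lc pairs: the strict support theorem used in Lemma \ref{strata} is not available for an arbitrary nef part.

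\section{Definitions and terminology}

We follow \cite[Sect.2]{Fuj22b} for analytic pairs; boundaries have real coefficients. A fibration is a proper surjective morphism with connected fibres. Subvarieties are irreducible. A $(1,1)$-class on a reduced space $X$ is an element of $H^1(X,\sH_X)$, where $\sH_X$ is the sheaf of real parts of holomorphic functions. It is represented by smooth local potentials, and it is K\"ahler if these can be chosen strictly plurisubharmonic (psh). We often use the same letter for a class and its pull-backs.

Let $Y$ be a reduced compact space in the Fujiki class. Every subvariety $V\subset Y$ has a K\"ahler resolution $\tilde V$. A class $\alpha$ on $Y$ is \emph{nef} if it is nef on every $\tilde V$. We then set
$$
\nd(\alpha,V)=\max\{k : \alpha^k\neq0 \text{ in } H^{2k}(\tilde V,\R)\}.
$$
Nefness and $\nd$ are invariant under surjective morphisms \cite{Pau98}, and $\alpha$ is big on $\tilde V$ if and only if $\nd(\alpha,V)=\dim V$ \cite{DP04}. An analytic subset is \emph{$\alpha$-trivial} if $\nd=0$ on each of its components.

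\begin{lemma}\label{kaehler}
Let $Y$ be as above.
\begin{enumerate}[\rm (a)]
\item A class on a space $X\supset Y$ that is K\"ahler on $Y$ is K\"ahler near $Y$.
\item A class on $Y$ is K\"ahler if and only if it is big on every $\tilde V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) see \cite[Prop.3.3]{DP04}; the argument, which comes from \cite[Thm.4]{Dem90}, is local near $Y$. In (b) the condition is clearly necessary. For the converse let $\theta$ represent the class. Choose K\"ahler currents with analytic singularities on resolutions of the components of $Y$, and add small logarithmic poles. This gives a nowhere dense analytic set $A\supset Y_{\rm sing}$ and a smooth function $\varphi$ on $Y\setminus A$ that tends to $-\infty$ along $A$ and satisfies $\theta+dd^c\varphi>0$. By induction on the dimension and (a), some $\theta+dd^cu$ is K\"ahler near $A$. A regularised maximum of $\varphi$ and $u-C$, with $C\gg0$, gives a K\"ahler form on $Y$.
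\end{proof}

In particular K\"ahler classes are stable under finite pull-back and under adding nef classes.

\begin{lemma}\label{van}
Let $p:M\to Z$ be a proper morphism from a manifold, $L$ a line bundle on $M$, and $\Gamma$ an snc divisor with coefficients in $[0,1)$. If $L-(K_M+\Gamma)$ is K\"ahler on $p^{-1}(z)_{\rm red}$, then $(R^jp_*L)_z=0$ for $j>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{kaehler}(a), Nadel's theorem \cite[Thm.5.11]{Dem12} applies on the preimages of small Stein neighbourhoods of $z$.
\end{proof}

Psh functions on a normal space extend across codimension two. Hence for a resolution $g:M\to X$ of a normal space and an effective exceptional divisor $E$,
\begin{equation}\label{star}
\text{every closed positive current in a class } g^*\beta+E \text{ is } \geq [E].
\end{equation}

From now on $S$ is a ball with centre $0$. A \emph{germ} is a complex space $X$, possibly non-reduced, that is proper over $S$ and has $X_0$ in the Fujiki class. We shrink $S$ without mention, and irreducibility refers to the germ along $X_0$. A compact space is a germ for the constant map.

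A nef class $\beta$ on the central fibre of a reduced irreducible germ $V$ is \emph{big over $0$} if there are a resolution $V'\to V$ and an effective $\R$-divisor $E$ such that $\beta-E$ is K\"ahler on $V'_0$. Then so is $\beta-\varepsilon E$ for $0<\varepsilon\leq1$. For compact $V$ this is the usual notion. K\"ahler classes on $V_0$ are big over $0$, and the property is preserved by finite covers.

The \emph{strata} of an slc pair are its irreducible components and its slc centres. A nef class is \emph{log big over $0$} if it is big over $0$ on every stratum. Note that the existence of such resolutions forces $X_0$ to be in the Fujiki class.

\begin{definition}
Let $W$ be a germ and $\alpha$ a nef class on $W_0$. A \emph{contraction} of $W$ is a morphism of germs $h:W\to Z$ with $h_*\sO_W=\sO_Z$ such that $\dim h(V)=\nd(\alpha,V)$ for every subvariety $V\subset W_0$. If it exists, $W$ is \emph{contractible}.
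\end{definition}

This is modelled on Keel's notion \cite{Kee99}. The fibres of $h$ in $W_0$ are the maximal connected $\alpha$-trivial analytic sets. The contraction is unique, as one sees from the Stein factorisation of the product of two of them. If $W'\to W$ is a morphism of germs, the Stein factorisation of $W'\to Z$ is the contraction of $W'$.

\begin{definition}
Let $X$ be a normal irreducible germ and $\alpha$ a nef class on $X_0$. An \emph{$\alpha$-multiplier ideal} is an ideal $\sJ=g_*\sO_M(-\fl B)$, where $g:M\to X$ is a resolution, $B$ is an snc $\R$-divisor with $g_*B\geq0$, and $a\alpha-(K_M+B)$ is K\"ahler on $M_0$ for some $a>0$.
\end{definition}

The condition $g_*B\geq 0$ just says that $\sJ\subset\sO_X$. We may blow up $M$ without changing $\sJ$: take the crepant pull-back of $B$ and add a small effective anti-ample exceptional divisor. If $f$ is a contraction of $X$, then Lemma \ref{van} for $g$ and $f\circ g$ gives
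\begin{equation}\label{nadel}
R^jf_*\sJ=0\qquad(j>0).
\end{equation}

\section{Convergence of formal functions}

In this section $g:M\to X$ is a resolution of a normal complex space of dimension $n$, the set $Q\subset X$ is analytic, and $F\subset Q$ is compact and analytic. Let $B$ and $E$ be $\R$-divisors supported on an snc divisor $\Sigma$, with $g_*B\geq0$, $E\geq0$ and $\Supp E=g^{-1}(Q)$. Let $W(t)\subset X$ be defined by
$$
\sJ(t)=g_*\sO_M(-\fl{B+tE}).
$$

\begin{proposition}\label{conv}
Suppose that, near $g^{-1}(F)$, the class $-(K_M+B)$ is K\"ahler and $-E$ has a smooth semipositive representative. Then the following holds for $t\gg0$. If $\phi$ is a holomorphic map from a neighbourhood of $F$ in $W(t)$ to $\C^N$ with $\phi^{-1}(0)\cap Q=F$, then $\phi|_{W(0)}$ extends holomorphically to a neighbourhood of $F$ in $X$.
\end{proposition}

Weakly pseudoconvex manifolds with negative canonical bundle are holomorphically convex \cite{Tak98}. Our difficulty is that $F$ is not known to have any pseudoconvex neighbourhood. We work instead on domains that are pseudoconvex up to a small error, and improve the domain and the map together.

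Shrink $X$ around $F$. There is a volume form $\mu$ on $M\setminus\Sigma$, locally $\prod|w_i|^{-2b_i}$ times a smooth volume form on $M$, whose Ricci form is the restriction of a K\"ahler form $\omega$ on $M$. There is also a psh function $\psi$ that is locally $\sum e_i\log|w_i|^2$ plus a smooth function. Here $b_i$ and $e_i$ are the coefficients of $B$ and $E$. After multiplying $E$ by a constant, $e^\psi$ is of class $C^1$. It is constant on the fibres of $g$.

We identify open subsets of $X$ with their preimages. Distances and derivatives are measured on $M$ with $\omega$, and $\|\cdot\|$ is the $L^2$-norm for $\mu$ and $\omega$ on the complement of $\Sigma$. We use three facts.

\begin{enumerate}[(A)]
\item A function that is holomorphic off $\Sigma$ is a section of $\sJ(t)\subset\sO_X$ if and only if it is locally square integrable for $e^{-t\psi}\mu$.
\item Let $P\Subset M$ have a continuous psh exhaustion that is smooth off $\Sigma$. Then $P\setminus\Sigma$ is complete K\"ahler. So every $\db$-closed $(0,1)$-form $v$ with $\|v\|<\infty$ equals $\db u$ with $\|u\|\leq\|v\|$, and the same holds with an additional psh weight \cite[Thms.4.1, 5.1]{Dem82}. Here $(0,k)$-forms are viewed as $(n,k)$-forms with values in $-K_M$.
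\item There is an integer $p$, depending only on $n$ and $B$, with the following property. If $u$ is holomorphic on a ball of radius $\delta\leq1$, centred in a fixed compact subset of $M$, then its derivatives of order $\leq2$ at the centre are bounded by $C\delta^{-p}\|u\|$. Indeed, apply the mean value inequality to $u\prod w_i^m$, where $m\geq\max|b_i|$, and then Cauchy's formula on a torus on which all $|w_i|\geq\delta/C$.
\end{enumerate}

\begin{lemma}\label{approx}
There is an absolute constant $C_0$ with the following property. Let $\rho$ be a continuous function on an open set $\Omega\Subset M$ such that $\{\rho\leq c\}$ is compact. Suppose that off $\Sigma$ it is smooth and $dd^c\rho\geq-\eta\omega$. Let $\lambda\geq1$ and $\delta>0$ satisfy $C_0\lambda\eta\leq\delta$. Then every $\db$-closed $L^2$-form $v$ of type $(0,1)$ on $\Omega\setminus\Sigma$ can be written on $\{\rho<c-3\delta\}\setminus\Sigma$ as
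$$
v=\db u+e,\qquad \|u\|\leq C_0\|v\|,\qquad\|e\|\leq C_0\lambda^{-1/2}\|v\|.
$$
\end{lemma}

\begin{proof}
Set $\sigma=3+(\rho-c)/\delta$ and $D=\{\sigma<3\}\setminus\Sigma$. Fix a smooth convex increasing function $\zeta$ that vanishes on $(-\infty,0]$ and satisfies $\zeta,\zeta''\geq1$ on $[1,3]$. If $C_0\geq2\zeta'(3)$, the Ricci form $\Theta$ of $\mu'=e^{-\lambda\zeta(\sigma)}\mu$ satisfies
$$
\Theta\geq\tfrac12\omega+\lambda\zeta''(\sigma)\,d\sigma\wedge d^c\sigma
$$
on $D$. Let $\chi$ be a fixed cut-off function of $\sigma$, equal to $1$ for $\sigma\leq1$ and to $0$ for $\sigma\geq2$. Then $|d\chi|_\Theta\leq C\lambda^{-1/2}$.

Let $\hat\omega$ be a K\"ahler metric on $D$ with Poincar\'e growth along $\Sigma$. Write $\|\cdot\|_\tau$ for the norm defined by $\mu'$ and $\Theta+\tau\hat\omega$. On $(0,1)$-forms it decreases with $\tau$, so
$$
\|v\|_\tau\leq\|v\|_0\leq\sqrt2\,\|v\|,\qquad\|(1-\chi)v\|_\tau\leq\sqrt2\,e^{-\lambda/2}\|v\|.
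$$
Fix $\tau>0$. Let $w$ be a test form on $D$, and let $w_1$ be its orthogonal projection to $\ker\db$. Then $\db^*w_1=\db^*w$ as distributions, and $\langle v,w\rangle_\tau=\langle v,w_1\rangle_\tau$. The support of $\chi$ in $D$ is complete, so the Bochner--Kodaira inequality applies to $\chi w_1$. It gives
\begin{align*}
|\langle v,\chi w_1\rangle_\tau|&\leq\|v\|_0\big(\|\db(\chi w_1)\|_\tau+\|\db^*(\chi w_1)\|_\tau\big)\\
&\leq C\|v\|\big(\|\db^*w\|_\tau+\lambda^{-1/2}\|w\|_\tau\big).
\end{align*}
The term $\langle(1-\chi)v,w_1\rangle_\tau$ obeys the same bound. By Hahn--Banach, $v=\db u_\tau+e_\tau$ with $\|u_\tau\|_\tau\leq C\|v\|$ and $\|e_\tau\|_\tau\leq C\lambda^{-1/2}\|v\|$. Take a weak limit as $\tau\to0$, and note that $\mu'=\mu$ and $\Theta=\omega$ on $\{\sigma<0\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{conv}]
Take $t\geq2p+8$ so large that $Q\subset W(t)$ as sets. Let $K$ be a small compact neighbourhood of $F$. Choose finitely many small open sets $U_a\subset X$ with closed embeddings $z_a$ into balls of radius $3$, and put $U_a(c)=\{|z_a|<c\}$. We can assume that the $U_a(1)$ cover $K$, and we fix a subordinate smooth partition of unity $(\chi_a)$ near $K$. Lift $\phi$ to holomorphic maps $\phi^0_a$ on $U_a$.

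We will fix a large $\lambda$ and then a small $r>0$. The constants $C$ do not depend on $\lambda$, $r$ or the index $j$. Set
$$
c_j=1+2^{-j},\qquad\delta_j=2^{-j}r/20.
$$
We construct decreasing open sets $\Omega_j\subset K$ and holomorphic maps $\phi_a^j$ on $\Omega_j\cap U_a(c_j)$. With $\phi^j=\sum\chi_a\phi^j_a$ and $\rho_j=|\phi^j|^2+e^\psi$, they will satisfy:
\begin{enumerate}[(i)]
\item $\{\rho_j\leq c_jr\}$ is a compact subset of $\Omega_j$;
\item $\|\phi_a^j-\phi_b^j\|\leq\delta_j^{p+3}$ and $|\phi_a^j-\phi_b^j|_{C^2}\leq\delta_j^2$;
\item for $j\geq1$, the $L^2$-norm and the $C^2$-norm of $\phi_a^j-\phi_a^{j-1}$ are at most $\delta_j^2$.
\end{enumerate}

\emph{Step 1. The case $j=0$.} On $K$ the function $\rho_0$ vanishes exactly along $F$. So (i) holds for $\Omega_0=\{x\in K:\rho_0<3r\}$ if $r$ is small. The components of $\phi^0_a-\phi^0_b$ lie in $\sJ(t)$. By (A), their norms on $\{e^\psi<4r\}\cap U_a(\frac52)\cap U_b(\frac52)$ are at most $Cr^{t/2}\leq Cr^{p+4}$. Together with (C) this gives (ii).

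\emph{Step 2. From $j$ to $j+1$.} Write $\delta=\delta_j$ and $c=c_jr$. By (iii) the maps $\phi^j_a$ are uniformly bounded in $C^2$, so $|d\rho_j|\leq C$. By (ii),
$$
\|\db\phi^j\|+\|\phi^j-\phi^j_a\|\leq C\delta^{p+3},\qquad|\phi^j-\phi^j_a|_{C^2}\leq C\delta^2.
$$
Since $|\phi_a^j|^2+e^\psi$ is psh, we get $dd^c\rho_j\geq-C\delta^2\omega$. If $\lambda r$ is small, Lemma \ref{approx} gives $\db\phi^j=\db u+e$ on $\{\rho_j<c-3\delta\}$, with
$$
\|u\|\leq C\delta^{p+3},\qquad\|e\|\leq C\lambda^{-1/2}\delta^{p+3}.
$$
Let $P_a\subset\Omega_j\cap U_a(c_j)$ be the set where $|\phi^j_a|^2+e^\psi<c-4\delta$. Then
$$
\{\rho_j<c-5\delta\}\cap U_a(c_j)\subset P_a\subset\{\rho_j<c-3\delta\}.
$$
By (i), the function $-\log(c_j^2-|z_a|^2)-\log(c-4\delta-|\phi_a^j|^2-e^\psi)$ is a psh exhaustion of $P_a$. So (B) gives $u_a$ on $P_a$ with $\db u_a=e$ and $\|u_a\|\leq\|e\|$. Set
$$
\phi_a^{j+1}=\phi^j-u-u_a,\qquad\Omega_{j+1}=\{\rho_j<c-6\delta\}.
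$$
On $P_a$ the difference $\phi_a^{j+1}-\phi_a^j$ is holomorphic off $\Sigma$ and has norm at most $C\delta^{p+3}$. By (A) it is holomorphic. Moreover
$$
\|\phi_a^{j+1}-\phi_b^{j+1}\|=\|u_a-u_b\|\leq C\lambda^{-1/2}\delta^{p+3}.
$$
We fix $\lambda$ so that this is at most $(\delta/2)^{p+3}$.

The ball of radius $\delta/C$ around any point of $\Omega_{j+1}\cap U_a(c_{j+1})$ lies in $P_a$. By (C), the $C^2$-norms in (ii) and (iii) are therefore at most $C\delta^3$, which proves both conditions for small $r$. In particular $|\rho_{j+1}-\rho_j|<\delta$. As $c_{j+1}r=c-10\delta$, the set $\{\rho_{j+1}\leq c_{j+1}r\}$ is closed in $\{\rho_j\leq c-9\delta\}$. This proves (i).

\emph{Step 3. The limit.} Since $\sum\delta_j=r/10$, every $\Omega_j$ contains $\Omega=\{\rho_0<r/2\}$. By (iii) the $\phi_a^j$ converge on $\Omega\cap U_a(1)$, and by (ii) the limits patch to a holomorphic map on $\Omega$. It differs from $\phi^0_a$ by a square integrable map. By (A) it agrees with $\phi$ on $W(0)$.
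\end{proof}

\section{Bimeromorphic geometry}

We start with a form of Kawamata's subadjunction that keeps track of the multiplier ideal. For subadjunction via positivity of direct images in the K\"ahler setting, see \cite{CH20, HP24}.

\begin{lemma}\label{push}
Let $q:T\to Y$ be a projective fibration of smooth irreducible germs, $B$ an snc $\R$-divisor on $T$, and $\gamma$ a class on $Y$. Suppose that $q^*\gamma-(K_T+B)$ has a smooth semipositive representative, and that $\sF=q_*\sO_T(-\fl B)$ is a non-zero sheaf of meromorphic functions on $Y$. Let $\kappa$ be a K\"ahler class on $Y_0$.

Then there are a smooth modification $p:Y'\to Y$ and an snc $\R$-divisor $B'$ such that $p_*\sO_{Y'}(-\fl{B'})=\sF$ and $\gamma+\kappa-(K_{Y'}+B')$ is K\"ahler on $Y_0'$.
\end{lemma}

\begin{proof}
Write $\sF^{**}=\sO_Y(D)$, and let $\theta$ represent $\gamma$. The line bundle $L=-\fl B-K_T$ has a metric with the singularities of $\{B\}$ and curvature $\geq-q^*\theta$. Its multiplier ideal is trivial.

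For a semipositively curved singular metric on $L$ with trivial multiplier ideal, the fibrewise $L^2$-metric on $q_*(K_{T/Y}+L)$ is semipositively curved \cite{PT18}, \cite[Thm.21.1]{HPS18}. Apply this locally over $Y$, after twisting by a potential of $\theta$. We obtain a closed positive current $\Theta$ in the class $\gamma+D-K_Y$. By Fubini's theorem its multiplier ideal is $\sF(-D)$.

Demailly's approximation together with strong openness (\cite[Sect.1]{Dem15}, \cite{GZ15}) gives, near the compact set $Y_0$, cohomologous currents with analytic singularities, the same multiplier ideal and an arbitrarily small negative part. Take one of them. On a log resolution $p$ it becomes $[G]+\theta'$, where $G$ is a divisor and $\theta'+\frac12\kappa$ is nef on $Y_0'$. Let $E'$ be effective and exceptional with $-E'$ ample over $Y$, and set
$$
B'=G-p^*D-K_{Y'/Y}+\varepsilon E'.
$$
For small $\varepsilon>0$ the direct image is $\sF$, and the class in question is the K\"ahler class $(\theta'+\frac12\kappa)+(\frac12\kappa-\varepsilon E')$.
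\end{proof}

\begin{lemma}\label{subadj}
Let $V$ be a normal irreducible germ and $\alpha$ a nef class on $V_0$. Let $q:T\to V$ be a projective fibration with $T$ smooth, and let $B$ be an snc $\R$-divisor such that $\sF=q_*\sO_T(-\fl B)$ is a non-zero ideal of $\sO_V$. Then $\sF$ is an $\alpha$-multiplier ideal in each of the following cases.
\begin{enumerate}[\rm (a)]
\item $T$ is compact and $a\alpha-(K_T+B)$ is K\"ahler for some $a>0$.
\item $K_T+B=q^*N$ for an $\R$-line bundle $N$, and $\alpha-N$ is nef and big over $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a resolution $Y\to V$ with $Y_0$ K\"ahler, blow up $T$ so that it maps to $Y$, and apply Lemma \ref{push}. In case (a) take a small $\kappa$ and $\gamma=a\alpha-\kappa$. In case (b) choose $Y$ and $E\geq0$ such that $\kappa=\alpha-N-\varepsilon E$ is K\"ahler on $Y_0$ for small $\varepsilon>0$, and use the crepant pull-back of $B$. Replacing it by $B+\varepsilon q^*E$ does not change the round-down, and we take $\gamma=N+\varepsilon E$.
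\end{proof}

In the rest of this section all spaces are compact. By flattening, a meromorphic fibration of a compact K\"ahler manifold $X$ has a model $M\to M_1\to Y$ of the following kind: $M$ and $Y$ are K\"ahler manifolds, $M\to M_1\to X$ are modifications, and $M_1$ is normal and equidimensional over $Y$. We call such a model \emph{prepared}. Every divisor in $M$ whose image has codimension $\geq2$ in $Y$ is then exceptional over $M_1$, and hence over $X$.

The next two lemmas are a cohomological form of the nef reduction \cite{BCE02}. Arguments close to the remainder of this section appear, for klt pairs, in \cite{Zha25}.

\begin{lemma}\label{descent}
Let $\alpha$ be a nef class on a compact K\"ahler manifold, and let $q:M\to Y$ be a prepared model of a meromorphic fibration with $\alpha$-trivial general fibre. Then $\alpha=q^*\alpha_Y$ for a class $\alpha_Y$ on $Y$.
\end{lemma}

\begin{proof}
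Let $m=\dim Y$ and $d=\dim M-m$; we may assume $m,d\geq1$. Choose K\"ahler forms $\omega_Y$ and $\omega$, the latter of volume one on the fibres. Let $\Theta\in\alpha$ be a closed positive current. Then $\Theta\wedge q^*\omega_Y^m$ has mass zero. Over the smooth locus of $q$ the vertical coefficients of $\Theta$ thus vanish, and by positivity so do the mixed ones. Being closed, $\Theta$ equals $q^*\Theta_Y$ there, where $\Theta_Y=q_*(\Theta\wedge\omega^d)$. The support theorem gives $\alpha=q^*\alpha_Y+E$ with a vertical $\R$-divisor $E$.

Adjust $\alpha_Y$ so that, for each prime divisor $P\subset Y$, the largest coefficient of $E$ along the divisors dominating $P$ is $0$. Suppose that one of these coefficients is negative. The fibres are connected, so a divisor $E_0$ over $P$ with coefficient $0$ meets one with negative coefficient in a set dominating $P$. This gives the contradiction
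$$
0>E\cdot E_0\cdot q^*\omega_Y^{m-1}\cdot\omega^{d-1}=\alpha\cdot E_0\cdot q^*\omega_Y^{m-1}\cdot\omega^{d-1}\geq0.
$$
So $E$ is exceptional over $M_1$. Its class comes from $M_1$, hence $E=0$ by \eqref{star}.
\end{proof}

\begin{lemma}\label{reduction}
Let $\alpha$ be a nef class on a compact K\"ahler manifold. There is a prepared model $q:M\to Y$ with $\alpha=q^*\alpha_Y$ such that no $\alpha_Y$-trivial subvariety of positive dimension passes through a very general point of $Y$.
\end{lemma}

\begin{proof}
Choose a model with $\alpha=q^*\alpha_Y$ and $\dim Y$ minimal. The cycle space of $Y$ has countably many components, each compact and in the Fujiki class \cite{Fuk82}. A $d$-dimensional subvariety $V$ is $\alpha_Y$-trivial if and only if $\alpha_Y\cdot\omega_Y^{d-1}\cdot V=0$, and this number is constant on each component. So if the lemma fails, there is a covering family $\sV\to P$, with $P$ a component, whose general member is irreducible and $\alpha_Y$-trivial of dimension $d>0$. Take $d$ maximal. Then no $\alpha_Y$-trivial subvariety of larger dimension passes through a very general point $y$.

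Suppose that the evaluation map $e:\sV\to Y$ is not bimeromorphic. Then two distinct irreducible members $V,V'$ pass through $y$. Since $e$ is flat over $y$, a component $P'$ of $e^{-1}(V)$ through $(V',y)$ dominates $V$. The pulled-back family $\sV'\to P'$ is irreducible and has $\alpha_Y$-trivial fibres, and $e$ maps its tautological section onto $V$. By Lemma \ref{descent}, the class $\alpha_Y$ on a model of $\sV'$ comes from a model of $P'$. It vanishes on the section, so it is zero. Thus $e(\sV')$ is an $\alpha_Y$-trivial subvariety containing $V\cup V'$, contrary to the choice of $d$.

So $e$ is bimeromorphic. Lemma \ref{descent} for $Y\dashrightarrow P$ now contradicts the minimality of $\dim Y$.
\end{proof}

\begin{lemma}\label{psef}
Let $\alpha$ be a nef class and $\omega$ a K\"ahler class on a compact manifold $Y$. If no $\alpha$-trivial curve passes through a very general point, then $K_Y+\omega+t\alpha$ is pseudoeffective for $t\gg0$.
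\end{lemma}

\begin{proof}
After blowing up, the MRC fibration is a morphism $r:Y\to R$ onto a K\"ahler manifold that is not uniruled \cite{Cam04, GHS03}. By Ou's theorem \cite{Ou25}, $K_R$ is pseudoeffective. Let $G$ be a very general fibre; we may assume $d=\dim G>0$. It is projective with $H^2(G,\sO_G)=0$, so $H=(\frac12\omega+t\alpha)|_G$ is an ample $\R$-divisor class.

\emph{Step 1. $K_G+H$ is pseudoeffective for $t\gg0$.} If it is not, a $(K_G+H)$-MMP ends with a Mori fibre space $G'$ \cite[Cor.1.3.3]{BCHM10}. The transform $H'$ is big, so $H'$ and $-K_{G'}$ are relatively ample. By \cite{MM86}, a contracted curve $C'$ with $H'\cdot C'<-K_{G'}\cdot C'\leq2d$ passes through a very general point. By the negativity lemma its strict transform $C$ satisfies $H\cdot C\leq2d$. Hence $\omega\cdot C\leq4d$ and $0<\alpha\cdot C\leq2d/t$. The first inequality leaves finitely many classes for $C$, so the second one bounds $t$.

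\emph{Step 2. Conclusion.} We use a rationality argument as in \cite{ClH24}. Choose $\xi\in H^2(Y,\Q)$ close to $\frac34\omega+t\alpha$, and set
$$
L=\xi-\frac{r^*r_*(\xi^{d+1})}{(d+1)\,\xi^d\cdot G}.
$$
This class does not change if a class from $R$ is added to $\xi$. All holomorphic $2$-forms on $Y$ come from $R$, so $\xi$ may be replaced by $\xi^{1,1}$ in the formula. Thus $L$ is a $\Q$-line bundle, and $L+r^*\gamma=\xi^{1,1}$ is K\"ahler for some class $\gamma$ on $R$. In particular $r$ is projective.

By Step 1 the class $K_G+L$ is big. There are only countably many choices for $\xi$, so we can assume that one multiple $m(K_{Y/R}+L)$ has sections on all general fibres. For a semipositively curved $L$, the relative $m$-Bergman metric on this bundle has semipositive curvature \cite{BP08}, \cite[Sect.4.2]{PT18}. Applying this locally over $R$, after twisting by a potential of $\gamma$, we see that $K_{Y/R}+\xi^{1,1}$ is pseudoeffective. Now add $K_R$ and the K\"ahler class $\omega+t\alpha-\xi^{1,1}$.
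\end{proof}

\begin{proposition}\label{abundant}
Let $X$ be a normal compact variety, $\alpha$ a nef class, and $\sJ=g_*\sO_M(-\fl B)$ an $\alpha$-multiplier ideal whose subspace $W$ is contractible. After blowing up $M$, there is a fibration $q:M\to Y$ onto a K\"ahler manifold such that $g^*\alpha=q^*\alpha_Y$ with $\alpha_Y$ nef and big.
\end{proposition}

\begin{proof}
Take $q$ from Lemma \ref{reduction}, and let $h$ be the contraction of $W$.

\emph{1st case. A component $V$ of $g^{-1}(W)$ dominates $Y$.} The fibres of $h\circ g$ on $V$ are $\alpha$-trivial. So their components through a very general point are contracted by $q$. Hence
$$
\dim Y\leq\dim h(g(V))=\nd(\alpha,V)=\nd(\alpha_Y,Y).
$$

\emph{2nd case. The set $g^{-1}(W)$ does not dominate $Y$.} Let $y\in Y$ be very general. The fibres of $g$ are connected and $\alpha$-trivial, so those meeting $q^{-1}(y)$ are contained in it. The nearby fibres of $g$ are then contracted by $q$ as well. Thus for a small neighbourhood $U$ of $y$ we have $q^{-1}(U)=g^{-1}(U')$ with $U'\subset X\setminus W$ open. Consequently $\sF=q_*\sO_M(-\fl B)$ equals $\sO_Y$ near $y$, and it is a sheaf of meromorphic functions on $Y$.

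Write $\sF^{**}=\sO_Y(D)$, and let $D^+$ be the positive part of $D$. Since $a\alpha-(K_M+B)$ is K\"ahler, $q$ is projective. Apply Lemma \ref{push} with a small $\kappa$ and $\gamma=a\alpha_Y-\kappa$, and push forward to $Y$. This shows that $a\alpha_Y-K_Y+D^+$ is big. By Lemma \ref{psef}, the class $t\alpha_Y+D^+$ contains a K\"ahler current $\Theta$ for $t\gg0$.

The divisor $q^*D^+$ is $g$-exceptional. Indeed, its components that dominate a divisor have negative coefficient in $B$, and the others are exceptional because the model is prepared. By \eqref{star} we have $q^*\Theta\geq[q^*D^+]$, hence $\Theta\geq[D^+]$. So $\Theta-[D^+]$ is a K\"ahler current in $t\alpha_Y$.
\end{proof}

\section{Construction of the contraction}

\begin{lemma}\label{glue}
Let $W'$ be a germ, $\alpha$ a nef class on $W'_0$, and $W\subset W'$ a closed subspace with ideal $\sK$. Let $\nu:V\to W'$ be finite with $V$ reduced, and suppose that $\sK\simeq\nu_*\sK_V$ for a coherent sheaf $\sK_V$. Suppose that there are contractions $h:W\to Z$ and $h_V:V\to Z_V$, and that $R^1h_{V*}\sK_V=0$. Then $W'$ is contractible in each of the following cases.
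\begin{enumerate}[\rm (a)]
\item $\nu(V)\subset W$.
\item $\sK_V=\sK\cdot\sO_V$, and the isomorphism is given by pull-back.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The spaces $W$ and $W'$ have the same support. The map $h\circ\nu$ is $h_V$ followed by a finite map. So $R^1h_*\sK=0$, and $h_*\sO_{W'}\to\sO_Z$ is onto. Lift the coordinates of a closed embedding of a small open set $U\subset Z$ into a ball. We get a proper map from $W'|_{h^{-1}(U)}$ to the ball, whose Stein factorisation is $(U,h_*\sO_{W'})$. Thus $(Z,h_*\sO_{W'})$ is a complex space, and it is the target of the contraction.

(b) Set $W_V=\nu^{-1}(W)$. The hypothesis says that $W'$ is the push-out of $W\leftarrow W_V\to V$. By the vanishing, the target $A$ of the contraction of $W_V$ is a closed subspace of $Z_V$. It is finite over $Z$.

The push-out $Z'$ of $Z\leftarrow A\to Z_V$ is a complex space (cf.\ \cite{Kau70}). To see this near a point of $Z$, extend local coordinates from $A$ to $Z_V$ and append generators of the ideal of $A$. This gives compatible finite maps to a ball, and $Z'$ is the analytic spectrum of the fibre product of the direct images of the structure sheaves. Since $Z\sqcup Z_V\to Z'$ is finite, the Stein factorisation of $W'\to Z'$ is a contraction.
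\end{proof}

\begin{theorem}\label{nklt}
Let $X$ be a normal irreducible germ and $\alpha$ a nef class on $X_0$. If the subspace $W$ defined by some $\alpha$-multiplier ideal is contractible (for example empty), then $X$ is contractible.
\end{theorem}

\begin{proof}
Write the ideal as $\sJ=g_*\sO_M(-\fl B)$. We use induction on $\dim X$.

\emph{Step 1. Choice of $Q$ and $E$.} If $X\neq X_0$, set $Q=X_0$. After blowing up, the maximal ideal of $0\in S$ generates $\sO_M(-E)$ for a divisor $E$.

If $X=X_0$ is compact, apply Proposition \ref{abundant}. After blowing up $Y$ and $M$ we have $\alpha_Y=\omega_Y+D$, with $\omega_Y$ K\"ahler and $D\geq0$. Set $E=q^*D$ and $Q=g(\Supp E)$. The class $\alpha_Y$ is big on every subvariety not contained in $D$. So a connected $\alpha$-trivial subset of $M$, for instance a fibre of $g$, is mapped by $q$ to a point or into $D$. Hence $q$ induces a fibration $X\setminus Q\to Y\setminus D$.

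In both cases $Q$ is compact, $\Supp E=g^{-1}(Q)$, and $\alpha-E$ is nef on $M_0$. Moreover every connected $\alpha$-trivial set that meets $Q$ lies in $Q$. We may assume that $B$ and $E$ are supported on one snc divisor. Put $B(t)=B+tE$. Then the ideals $\sJ(t)$ of Section 3 are $\alpha$-multiplier ideals.

\emph{Step 2. Every $W(t)$ is contractible.} Increase the coefficients of $B$ along $E$ slightly and generically. This does not change $\sJ$, and now $\fl{B(t)}$ jumps along one component at a time. Suppose that it jumps at $t$ along $T$. Let $\sJ^-$ and $W^-$ be the ideal and the subspace just before the jump. By induction on the jumps, $W^-$ is contractible.

Set $L=T-\fl{B(t)}$. Lemma \ref{van} gives $R^1g_*\sO_M(L-T)=0$, so
$$
\sJ^-/\sJ(t)\simeq g_*\sO_T(L).
$$
Let $T\to V\xrightarrow{\nu}X$ be the Stein factorisation, and let $\sK_V$ be the direct image of $\sO_T(L)$ on $V$. We may assume $\sK_V\neq0$. It is torsion-free, so $\nu$ factors through $W(t)$. We have
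$$
L|_T-(K_T+\{B(t)\}|_T)=-(K_M+B(t))|_T.
$$
So by Lemma \ref{van} and the Leray sequence, $R^1h_{V*}\sK_V=0$ as soon as $V$ has a contraction $h_V$. If $\nu(V)\subset W^-$, it has one, and Lemma \ref{glue}(a) applies.

Suppose that $\nu(V)\not\subset W^-$. At a general point of $g(T)$ the function $1$ lies in $\sJ^-$ but not in $\sJ(t)$. So $T$ has coefficient $0$ in $L$, and hence coefficient $1$ in $B(t)$. Thus $L|_T=-\fl{B_T}$ for $B_T=(B(t)-T)|_T$, and the surjection $\sJ^-\to\nu_*\sK_V$ is the restriction of functions. Therefore $\sK_V=\sJ^-\cdot\sO_V$.

The divisor $T$ is compact, so $\sK_V$ is an $\alpha$-multiplier ideal by Lemma \ref{subadj}(a). Its subspace maps to $W^-$ and is therefore contractible. Since $\dim V<\dim X$, the variety $V$ is contractible. Now Lemma \ref{glue}(b) applies.

\emph{Step 3. Functions near a fibre.} Replace $B$ by $B(t_0)$ with $t_0\gg0$, so that $Q\subset W$. Let $h$ be the contraction of $W$, and let $F\subset Q$ be one of its fibres. We show that $F$ is the zero set of a holomorphic map $H$ on a neighbourhood in $X$, whose fibres in $Q$ are fibres of $h$.

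The set $g^{-1}(F)$ is $\alpha$-trivial, so $-(K_M+B)$ is K\"ahler near it by Lemma \ref{kaehler}. The class $-E$ is semipositive there. If $X\neq X_0$, this is shown by $\psi=\log|\pi\circ g|^2$. In the compact case the maximality of $F$ gives $g^{-1}(F)=q^{-1}(F_Y)$ for an $\alpha_Y$-trivial set $F_Y$. Then $-D$ is K\"ahler near $F_Y$. So there is a strictly psh function $\psi_Y$ near $F_Y$ with logarithmic poles along $D$, and we take $\psi=\psi_Y\circ q$.

For $t\gg0$ let $\phi$ be the contraction of $W(t)$, followed by a local embedding centred at the image of $F$. By Proposition \ref{conv}, $\phi|_W$ extends to a holomorphic map $H$ near $F$. If $X\neq X_0$, we append $\pi$ to $H$ and are done.

In the compact case $H\circ g$ descends to a map $H_Y$ near $F_Y$. For small $c>0$, the neighbourhood $U=\{|H_Y|^2+e^{\psi_Y}<c\}$ of $F_Y$ has a psh exhaustion. Let $y\in U\setminus F_Y$ with $H_Y(y)=0$. Then $y\notin q(g^{-1}(W))$. Choose coordinates $w$ centred at $y$, and a cut-off function $\chi$ that equals $1$ near $y$ and has support disjoint from $q(g^{-1}(W))$.

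For $m\gg m'\gg0$, the weight $m\psi_Y+m'\chi\log|w|^2$ is psh. By (B) we can solve $\db u=\db(\chi\circ q)$ on $q^{-1}(U)$ with this weight. By (A), the function $\chi\circ q-u$ is a section of $\sJ$, so it vanishes on $W$. It is constant on $q^{-1}(y)$, and its value there is $1$ because $m'$ is large. By noetherianity, appending finitely many such functions to $H$ gives $H^{-1}(0)=F$ on a smaller neighbourhood.

\emph{Step 4. Patching.} Since $F$ is compact, $H$ maps a neighbourhood $U_F$ of $F$ properly to a small ball. Let $f_F:U_F\to Z_F$ be the Stein factorisation. Its fibres are the maximal compact connected analytic subsets of $U_F$, and $\psi$ is constant on each of them. So a fibre that meets $Q$ lies in $Q$, and it is a fibre of $h$. In the compact case the other fibres are fibres of $q$, because $\psi_Y$ is strictly psh and $H$ descends to $Y$.

Thus the maps $f_F$, together with $X\setminus Q\to Y\setminus D$ in the compact case, have the same fibres through points of $X_0$. If two of them share a fibre, then by maximality they share all nearby fibres. After shrinking $S$ and the open sets, finitely many of them patch to a proper morphism $f:X\to Z$ with $f_*\sO_X=\sO_Z$.

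For a subvariety $V\subset Q$ we have $\dim f(V)=\dim h(V)=\nd(\alpha,V)$. For any other $V\subset X_0$ the equality $\dim f(V)=\nd(\alpha,V)$ holds because $\alpha_Y$ is big on the image of $V$ in $Y$.
\end{proof}

\section{Semi-log canonical case}

Let $(X,\Delta)$ be an slc germ, and let $g:M\to X$ be a projective log resolution of its normalisation. Write $K_M+B=g^*(K_X+\Delta)$. The strata of $M$ are its components and the components of intersections of divisors in $B^{=1}$. Their images are the strata of $X$. On a stratum $T$ we define $B_T$ by adjunction. In the algebraic setting the following facts go back to \cite{Amb03} and \cite[Ch.4-5]{Kol13}.

\begin{lemma}\label{strata}
Let $T$ be a stratum of $M$.
\begin{enumerate}[\rm (a)]
\item Every union of strata of $X$ is seminormal. A stratum of $X$ is normal outside the smaller strata that it contains.
\item $g_*\sO_T(-\fl{B_T})\subset g_*\sO_T$.
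\item Let $x$ lie on a stratum of $X$ that does not contain $g(T)$. Then every connected component of $T\cap g^{-1}(x)$ meets $B_T^{=1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over a small neighbourhood of a point $x\in X$, and replace the strata by their local components over $x$.

(a) Let $W$ be a union of strata. By \cite[Thms.10.1, 4.4]{Fuj22b} there is a projective morphism $u:Y\to W$ from an snc pair, with $u_*\sO_Y=\sO_W$, such that the images of the strata of the pair are the strata contained in $W$. Since $Y$ is seminormal, so is $W$. For $W=C_1\cup C_2$, the connectedness of $u^{-1}(x)$ gives a stratum through $x$ inside $C_1\cap C_2$. So there is a smallest stratum $C_x$ through $x$. For $W=C_x$ all strata of $Y$ dominate $W$. Then $u$ factors through the normalisation, so $C_x$ is normal.

(b) We may assume that $X$ is normal. Write $B=B^+-B^-$. The pair $(M,B^+)$ is dlt, and $K_M+B^+$ is equivalent over $X$ to the effective exceptional divisor $B^-$. As in the construction of dlt blow-ups \cite{Fuj22a}, finitely many steps of a $(K_M+B^+)$-MMP over $X$ contract $B^-$. The result is a dlt pair that is crepant over $X$.

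These steps are isomorphisms off $B^-$, which does not contain $T$. So $(T,B_T)$ is crepant bimeromorphic over $X$ to a normal pair $(T',B_{T'})$ with $B_{T'}\geq0$. A section of $\sO_T(-\fl{B_T})$ is locally square integrable for the residue measure. It therefore has no poles on $T'$, and so it is holomorphic.

(c) It is enough to show that $T$ contains a stratum with image $C_x$.

Suppose first that $X$ is normal. Let $R$ be the union of the strata with image $C_x$, and assume that $T\cap R=\emptyset$. After blowing up strata, $T$ and $R$ are disjoint divisors. The divisor $P=\lceil-B^{<1}\rceil$ is effective and exceptional, and
$$
P-R-T\sim_{\R,g}K_M+\{B\}+(B^{=1}-R-T).
$$
By the strict support theorem \cite[Thm.3.5]{Fuj22b}, every associated subvariety of $R^1g_*\sO_M(P-R-T)$ is the image of a stratum of $(M,B^{=1}-R-T)$. None of these lies in $C_x$. The section of $g_*\sO_{R\sqcup T}(P)$ that equals $1$ on $R$ and $0$ on $T$ is supported in $C_x$. So it lifts to $g_*\sO_M(P)=\sO_X$. The lift takes both values $1$ and $0$ at $x$, which is absurd.

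In general let $X_i$ be the branches of $X$ at $x$, and let $C_i\subset X_i$ be the image of the smallest stratum of the normalisation of $X_i$. Suppose that $X_1$ and $X_2$ share a divisor. Its two strict transforms $(T_i,B_{T_i})$ are crepant bimeromorphic over $X$, because the two residues agree up to sign (cf.\ \cite[Ch.5]{Kol13}). So their strata have the same images. By the normal case $C_i$ is the smallest of these images, hence $C_1=C_2$. Since $X$ is $S_2$, its branches are connected in codimension one. Thus $C_i=C_x$ for all $i$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{precise}]
\emph{Step 1. The contraction.} In case (b) of Theorem \ref{precise}, pass to a higher resolution and add a small effective divisor to $B$. This shows that $\sO_X$ is an $\alpha$-multiplier ideal, and Theorem \ref{nklt} and \eqref{nadel} give $f$.

In case (a), number the strata $V_1,\dots,V_r$ of $X$ by increasing dimension, and set $W_i=V_1\cup\dots\cup V_i$ with the reduced structure. We show by induction that $W_i$ has a contraction $h_i$ with $R^jh_{i*}\sO_{W_i}=0$ for $j>0$, starting from the empty union.

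Let $\nu:V\to V_i$ be the normalisation, and let $I\subset\sO_V$ be the reduced ideal of $\nu^{-1}(W_{i-1})$. Choose a minimal stratum $T$ of $M$ with $g(T)=V_i$, and let
$$
T\xrightarrow{\ q\ }V'\xrightarrow{\ \tau\ }V
$$
be the Stein factorisation. By Lemma \ref{strata}(b), the sheaf $I'=q_*\sO_T(-\fl{B_T})$ is the reduced ideal of $q(B_T^{=1})$. By the minimality of $T$ this set lies over $W_{i-1}$. By Lemma \ref{strata}(c) it is the whole preimage of $W_{i-1}$.

Lemma \ref{subadj}(b) shows that $I'$ is an $\alpha$-multiplier ideal. Its subspace maps to $W_{i-1}$, so $V'$ is contractible by Theorem \ref{nklt}. Then the Galois closure $V''$ of $\tau$ has a contraction $V''\to Z''$. By uniqueness the Galois group $G$ acts on $Z''$, and $h_V:V\to Z''/G$ is a contraction. The trace makes $I$ a direct summand of $\tau_*I'$. So $R^jh_{V*}I=0$ for $j>0$ by \eqref{nadel}.

By Lemma \ref{strata}(a), the map $\nu$ is an isomorphism off $W_{i-1}$, and $W_i$ is seminormal. Hence $\nu_*I$ is the ideal of $W_{i-1}$ in $W_i$. Lemma \ref{glue}(b) gives $h_i$, and the vanishing follows from
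$$
0\to\nu_*I\to\sO_{W_i}\to\sO_{W_{i-1}}\to0.
$$
We set $f=h_r$. If $\alpha-(K_X+\Delta)$ is K\"ahler on $X_0$, then $-(K_X+\Delta)$ is K\"ahler on the fibres of $f$ in $X_0$, and so it is $f$-ample.

\emph{Step 2. Descent of the class.} Suppose now that $\alpha$ is defined on $X$, with representative $\theta$. Let $F=f^{-1}(z)_{\rm red}$ for some $z\in Z_0$. Choose a proper hypercovering $F^{(\bullet)}\to F$ by compact K\"ahler manifolds. Its de Rham complex computes $H^*(F,\R)$ \cite{Del74}.

Since $F$ is $\alpha$-trivial, we have $\theta=dd^cu$ on $F^{(0)}$. The difference of the two pull-backs of $u$ to $F^{(1)}$ is pluriharmonic, hence locally constant. So $\theta$ is the total differential of $d^cu$, and $\alpha$ vanishes in $H^2(F,\R)$. The sequence $0\to\R\to\sO_X\to\sH_X\to0$ and the vanishing of $R^1f_*\sO_X$ give an injection
$$
(R^1f_*\sH_X)_z\hookrightarrow H^2(F,\R).
$$
Thus, after shrinking $S$, the class $\alpha$ maps to zero in $H^0(Z,R^1f_*\sH_X)$.

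Moreover $f_*\sH_X=\sH_Z$. Indeed, a section of $\sH_X$ near a fibre is constant on that fibre. Its local conjugates are then locally constant on the fibre, so they can be normalised to agree. The Leray sequence now gives $\alpha=f^*\alpha_Z$.

Every subvariety $C\subset Z_0$ is the image of a subvariety $V\subset X_0$. So $\alpha_Z$ is nef on $C$, and $\nd(\alpha_Z,C)=\nd(\alpha,V)=\dim C$. By Lemma \ref{kaehler}, the class $\alpha_Z$ is K\"ahler near $Z_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cone}]
Let the $\Gamma_i$ represent the classes of all rational curves in $X_0$ that satisfy the stated bounds. For a K\"ahler class $\omega$, those with $(K_X+\Delta+\omega)\cdot\Gamma_i<0$ have bounded volume, so there are finitely many of them. As in the projective case, it follows that the right-hand side $\mathcal N$ of the formula is closed.

If $\mathcal N\neq\NA$, there is a nef class $\beta$ that is not K\"ahler but is positive on $\mathcal N\setminus0$. Then $t\beta-(K_X+\Delta)$ is K\"ahler for $t\gg0$. Theorem \ref{main} gives a projective contraction of $\beta$, and by Lemma \ref{kaehler} it has a fibre of positive dimension in $X_0$.

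For a projective morphism from an lc pair with relatively ample $-(K+\Delta)$, a component of a fibre of dimension $d>0$ is covered by rational curves of $-(K+\Delta)$-degree at most $2d$ \cite{Fuj22c}. Applied to the normalisation of $X$, this gives some $\Gamma_i$ with $\beta\cdot\Gamma_i=0$, a contradiction.

So $\NA$ is locally polyhedral on the negative side, and a negative extremal face has a nef supporting class $\beta$. Apply Theorem \ref{main} to $t\beta$ with $t\gg0$.
\end{proof}

\begin{remark}\label{sharp}
Let $T$ be the square of an elliptic curve, and let $\alpha_T$ be the class of $i\,d\ell\wedge d\bar\ell$, where $\ell=z_1+\sqrt2z_2$. This class is nef of numerical dimension one and positive on every curve, so $T$ is not contractible. Let $A$ be ample on $T$, and let $p:X=\mathbb P(\sO_T\oplus A)\to T$ have tautological class $\xi$. Identify $T$ with the section of class $\xi-p^*A$.

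The class $\alpha=p^*\alpha_T$ is not the pull-back of a K\"ahler class. Yet $(X,T)$ is lc and $\alpha-(K_X+T)=\alpha+\xi$ is nef and big. Moreover $\alpha-(K_X+(1+\varepsilon)T)$ is K\"ahler for $0<\varepsilon<1$. So already for smooth threefolds, Theorem \ref{main} fails if ``log big'' is weakened to ``big'', or if the pair is not log canonical.
\end{remark}

\end{document}
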